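\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\eps}{\varepsilon}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\av}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\title{Absolute continuity of the spectrum for universal covers of almost hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Laplacian on the universal cover of a closed manifold has purely absolutely continuous spectrum if the sectional curvature differs from $-1$ by at most a small constant depending only on the dimension.
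\end{abstract}

\tableofcontents

\section{Introduction}

Let $M$ be a closed Riemannian manifold of dimension $n\ge2$ and negative curvature, let $X$ be its universal cover, and put $\rho=(n-1)/2$. Suppose first that the curvature is $-1$. The gradient $N$ of a Busemann function then has constant divergence $2\rho$, and for real $u\in C_c^\infty(X)$ and $\lambda\in\mathbb R$ one obtains the Rellich identity
\begin{equation}\label{classical}
 \int_X|\nabla^\perp u|^2=-\int_X(Nu+\rho u)(\Delta+\lambda)u,
\end{equation}
where $\nabla^\perp$ is the gradient along the horospheres. So an $L^2$-eigenfunction is constant on horospheres, and hence zero. Kato's theory of smooth operators even shows that the spectrum is purely absolutely continuous. This method was developed by Xavier \cite{X} and Donnelly and Garofalo \cite{DG}. Ballmann, Mukherjee and Polymerakis \cite{BMP} applied it to homogeneous Hadamard manifolds, and to negatively curved ones in which all horospheres with a given centre have the same constant mean curvature.

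For variable curvature it is an old question, belonging to the circle of Yau's problems on the point spectrum of complete manifolds \cite[Chapter VIII]{SY}, whether $X$ can have $L^2$-eigenfunctions or other singular spectrum. The bottom of the spectrum was analysed by Ledrappier and Lim \cite{LL}, and recent results on discrete analogues are due to Nachmias \cite{Na} and Bordenave \cite{Bo}. The obstacle is that (\ref{classical}) acquires an error term which has no sign and does not decay. Even a small error of this kind matters: without a cocompact group, curvature tending to $-1$ at infinity is compatible with dense eigenvalues and with singular continuous spectrum \cite{JL1,JL2}.

We answer the question for all sufficiently pinched metrics, in every dimension and at all energies. Theorem \ref{main} gives a number $\eps_n>0$, depending only on $n$, such that
\begin{equation}\label{result}
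 -1-\eps_n\le\sec_M\le-1\quad\Longrightarrow\quad L^2(X)=L^2(X)_{\rm ac}.
\end{equation}
Moreover the density of states is locally bounded, and a small periodic potential may be added. Nothing is assumed about the derivatives of the curvature, the diameter, the injectivity radius or the fundamental group of $M$. After scaling, (\ref{result}) covers a $C^2$-neighbourhood of every closed hyperbolic metric. It also covers the sufficiently pinched manifolds of Gromov and Thurston \cite{GT}, which carry no hyperbolic metric. We do not compute $\eps_n$, and we do not settle the case of arbitrary pinching.

The proof starts from Proposition \ref{rellich}, a substitute for (\ref{classical}) which is uniform in the energy. It forces the columns of a narrow spectral projection to look like real plane waves in most places. By Proposition \ref{twobeams}, two such waves with different directions have nonzero mutual flux. If the density of states were unbounded, these fluxes would be negligible, so waves from different directions could not merge. But a wave which merges with no other is diluted as it spreads, and on a compact quotient this cannot happen everywhere. That branching can protect absolutely continuous spectrum is known for trees, see \cite{ASW,KLW}; the arguments there use the recursion for the Green function.

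\section{Preliminaries}

Throughout, $M=\Gamma\backslash X$ is a smooth closed connected Riemannian manifold, $V$ is a smooth real function on $M$, and
\begin{equation}\label{pinch}
 -(1+\eps^{2n+2})^2\le\sec\le-1,\qquad |V|\le\eps .
\end{equation}
The number $\eps>0$ is small in terms of $n$. Positive constants $c,C$, and those implied by $O$ and $\asymp$, depend only on $n$ unless we say otherwise. We write $\Delta=\dv\nabla$ and consider $H=-\Delta+V$ on $L^2(X)$. By \cite{Mc} its spectrum lies in $[\rho^2-\eps,\infty)$. Let $\cF$ be a bounded Borel fundamental domain for $\Gamma$.

\begin{definition}
For a bounded Borel set $I\subset\mathbb R$, the spectral projection $E_I=1_I(H)$ has a smooth, real, symmetric and $\Gamma$-invariant kernel. The \emph{density of states} is the locally finite measure given by the $\Gamma$-trace \cite{At},
\[
 \tau(I)=\int_\cF E_I(y,y)\,dy=\int_\cF\int_XE_I(x,y)^2\,dx\,dy .
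\]
In particular $\tau(I)=0$ implies $E_I=0$.
\end{definition}

For $\xi\in\partial X$ let $b$ be a Busemann function tending to $-\infty$ at $\xi$. It is smooth, since horospheres are the projections of the strong unstable manifolds of a smooth Anosov flow. Let $N=\nabla b$, let $\varphi_s$ be the flow of $N$, and put $\Pi=g-db\otimes db$, where $g$ is the metric.

\begin{theorem}\label{horo}\emph{\cite{HI}}
One has $\Pi\le\Hess b\le(1+\eps^{2n+2})\Pi$. If two points of a horosphere have intrinsic distance $D$ and distance $d$ in $X$, then $2\sinh(d/2)\le D$.
\end{theorem}

Thus $\mu:=\Delta b-2\rho$ lies in $[0,2\rho\eps^{2n+2}]$, and for $s\ge0$ the map $\varphi_s$ expands horospheres by a factor between $e^s$ and $e^{(1+\eps)s}$. An intrinsic ball $\mathcal D_r$ of radius $r$ in a horosphere satisfies
\begin{equation}\label{area}
 \operatorname{area}\mathcal D_r\asymp r^{n-1}\quad(r\le1),\qquad \operatorname{area}\mathcal D_r\le Cr^n\quad(r\ge1).
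\end{equation}
For the first statement, compare $\bigcup_{|s|\le r}\varphi_s\mathcal D_r$ with balls in $X$. For the second, apply $\varphi_{-\log r}$. By the Gauss equation the horospheres have uniformly bounded curvature, so the next theorem applies to them.

\begin{theorem}\label{buser}\emph{\cite{Bu}, \cite[Section 5.6]{SC}}
On a ball of radius $r$ in a complete manifold of dimension at most $n$ with $\Ric\ge-C$, every function $v$ of mean zero satisfies $\int v^2\le Ce^{Cr}r^2\int|\nabla v|^2$.
\end{theorem}

\begin{theorem}\label{harmonic}\emph{\cite{JK}}
Every ball of radius $c$ in $X$ has harmonic coordinates in which $(g_{ij})$ and its inverse have $C^{1,1/2}$-norm at most $C$.
\end{theorem}

We fix a frequency $k>0$ with $k^2\ge\eps$ and put
\[
 \kappa=1+k,\qquad \nu=\sqrt\kappa .
\]

\begin{definition}
A \emph{beam} is a pair $(u,\xi)$, where $\xi\in\partial X$ and $u$ is a smooth real function with $u,\nabla u,\Delta u\in L^2(X)$. We attach to it the functions
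\begin{gather*}
 W=Nu+\rho u,\qquad f=(\Delta+\rho^2+k^2)u,\qquad \sigma=|\nabla^\perp u|^2,\\
 e=W^2+k^2u^2,\qquad \dd=\kappa\sigma+\kappa^2f^2,\qquad \cE=|\nabla u|^2+\kappa^2u^2 .
\end{gather*}
Here $e$ is the radial energy, and $\dd$ measures the failure of $u$ to be a plane wave.
\end{definition}

Since $\kappa^2\le4k^2/\eps$, we have
\begin{equation}\label{compare}
 e\le C\cE,\qquad \eps\kappa^2u^2\le4e,\qquad \eps\,\cE\le C(e+\sigma).
\end{equation}

\begin{definition}
For $z,x\in X$ let $s=b(x)-b(z)$, and let $D$ be the intrinsic distance from $z$ to $\varphi_{-s}x$ in the horosphere through $z$. Put
\begin{align*}
 K_0(z,x)&=\nu^{n-1}e^{-|s|/2}(1+\nu D)^{-n-2},\\
 K_1(z,x)&=\nu^{n-1}e^{-|s|/4}(1+\nu D)^{-n-1},
\end{align*}
and $A_iF(z)=\int_XK_i(z,x)F(x)\,dx$. The \emph{mass} of a beam is $m=A_0e$. For fixed $z$ we also use the \emph{boxes} $Q_R=\{x:|s|\le R,\ \nu D\le R\}$.
\end{definition}

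\begin{lemma}\label{means}
Let $0\le F\in L^1(X)$. Then $A_iF$ is locally Lipschitz, and almost everywhere
\[
 |NA_iF|\le CA_iF,\qquad|\nabla A_iF|\le C\nu A_iF.
\]
If $w>0$ and $\log w$ is $\frac18$-Lipschitz, then $\int wA_iF\asymp\int wF$.
\end{lemma}

\begin{proof}
When $z$ moves in its horosphere, $s$ is constant and $D$ is $1$-Lipschitz. When $z$ moves along the flow, $s$ and $\log D$ are $2$-Lipschitz. This gives the first assertion. By Theorem \ref{horo} we have $d(z,x)\le|s|+2\log(1+D)$, so $w(z)/w(x)$ and its inverse are at most $e^{|s|/8}(1+D)^{1/4}$. Integrating over one horosphere at a time and using (\ref{area}), we get $\int K_i(z,x)w(z)\,dz\asymp w(x)$.
\end{proof}

\section{The Rellich inequality}

We have no uniform bound for $\nabla\mu$. We therefore smooth $b$ at the scale $1/\nu$.

\begin{lemma}\label{smooth}
Let $t=1/\kappa$. There is a smooth function $B$ such that, with $Y=\nabla B$, $a=\Delta B-2\rho$ and $\beta=|Y|^2-1$, each of the functions
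\begin{gather*}
 |a|,\qquad t^{1/2}|\nabla a|,\qquad |Na|,\qquad t^{-1/2}|Y-N|,\qquad|\Hess B-\Pi|,\\
 t^{-1}|\beta|,\qquad t^{-1/2}|\nabla\beta|,\qquad|\Delta\beta|
\end{gather*}
is bounded by $C\eps^2$.
\end{lemma}

\begin{proof}
For bounded smooth $F$, the Omori--Yau maximum principle and interior estimates in the coordinates of Theorem \ref{harmonic} give
\begin{equation}\label{elliptic}
 \|F\|_\infty\le\|F-t\Delta F\|_\infty,\qquad t^{1/2}\|\nabla F\|_\infty\le C\big(\|F\|_\infty+t\|\Delta F\|_\infty\big).
\end{equation}
Let $a=\int_0^\infty e^{-r}e^{rt\Delta}\mu\,dr$ be the bounded solution of $a-t\Delta a=\mu$, and put $B=b+ta$. Then $\Delta B=2\rho+a$ and $Y-N=t\nabla a$. By (\ref{elliptic}),
\begin{equation}\label{abound}
 |a|+t^{1/2}|\nabla a|+t|\Delta a|\le C\eps^{2n+2}.
\end{equation}

Put $S=\Hess B-\Pi$ and take harmonic coordinates around a point $x_0$. Let $L$ be the affine function of the coordinates with the same $1$-jet as $b$ at $x_0$. On the ball of radius $c\sqrt t$ we have $B-L=O(t)$ and $\Delta(B-L)=2\rho+a$. By the Schauder estimate, $S$ is bounded by $C$ on the ball of half this radius, and its $C^{1/2}$-seminorm there is at most $Ct^{-1/4}$. Hence $|S|\ge|S(x_0)|/2$ on a ball of radius $c|S(x_0)|^2\sqrt t$. On the other hand $S=t\Hess a+O(\eps^{2n+2})$. So (\ref{abound}) and the interior $W^{2,2}$-estimate bound the mean of $|S|^2$ over the ball of half the radius by $C\eps^{4n+4}$. It follows that $|S(x_0)|^{2n+2}\le C\eps^{4n+4}$, that is, $|S|\le C\eps^2$.

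Finally, $2t\,Ya=2Y\cdot(Y-N)=\beta+|Y-N|^2$. Bochner's formula therefore reads
\[
 t\Delta\beta-\beta=2t\big(|\Hess B|^2+\Ric(Y,Y)\big)+|Y-N|^2 .
\]
The right side is $O(t\eps^2)$, because $|\Pi|^2=n-1$. Now (\ref{elliptic}) gives the three bounds for $\beta$. The bound for $Na$ follows from $\beta=2t\,Na+t^2|\nabla a|^2$.
\end{proof}

\begin{proposition}\label{rellich}
For every beam there is a smooth vector field $\Phi$ with
\begin{align}
 \kappa\dv\Phi&\ge\tfrac12\kappa\sigma-C\eps e-C\kappa|f|\sqrt{e+\sigma},\label{R1}\\
 \nu|\Phi-eN|&\le C\big(\sqrt{e\kappa\sigma}+\kappa\sigma+\eps e\big).\label{R2}
\end{align}
\end{proposition}

\begin{proof}
In the notation of Lemma \ref{smooth} let $Z=(1-\beta/2)Y$, so that
\[
 \dv Z=(1-\beta/2)(2\rho+a)-\tfrac12Y\beta .
\]
Put $U=u^2$ and $\Psi=(YU)\nabla\beta-(\nabla\beta\cdot\nabla U)Y$, and define
\[
 \Phi=2(Zu)\nabla u-\big(|\nabla u|^2-(\rho^2+k^2)u^2\big)Z+(\dv Z)\,u\nabla u-\tfrac14\Psi .
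\]
If we replace $Z$, $\dv Z$, $\Psi$ by $N$, $2\rho$, $0$, this field becomes $(e-\sigma)N+2W\nabla^\perp u$. The replacement changes it by $O(\eps^2t^{1/2}\cE)$. So (\ref{R2}) follows from (\ref{compare}).

The usual Rellich computation gives
\begin{equation}\label{divphi}
 \dv\Phi=f(2Zu+u\dv Z)+2\nabla_{\nabla u}Z\cdot\nabla u+\tfrac12\nabla\dv Z\cdot\nabla U-\tfrac14\dv\Psi .
\end{equation}
The first term is $f(2W+O(\eps^2\sqrt\cE))=O(|f|\sqrt{e+\sigma})$. For the second, write $\nabla u=xY+p$ with $x\in\mathbb R$ and $p\perp Y$. Since $\Hess B(Y,\cdot)=\frac12d\beta$, that term equals
\[
 (2-\beta)\Hess B(p,p)+(1-2\beta)\,x\,p\cdot\nabla\beta-\tfrac32\beta x^2\,Y\beta .
\]
We have $\Hess B(p,p)=(1+O(\eps^2))|p|^2$ and $\sqrt\sigma\le|p|+C\eps^2t^{1/2}|\nabla u|$. So the second term is at least $\frac32\sigma-C\eps^2t\cE$. Next,
\[
 \dv\Psi=(\Delta\beta)YU+\Hess B(\nabla\beta,\nabla U)-(\Delta B)\nabla\beta\cdot\nabla U-\Hess\beta(Y,\nabla U).
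\]
Thus $\Hess\beta$ cancels between the last two terms of (\ref{divphi}). What remains of them is
\[
 \tfrac12\nabla a\cdot\nabla U+O(\eps^2|\nabla U|)=O(\eps^2)\big(|u||\nabla u|+\nu|u|\sqrt\sigma\big)=O(\eps^2)(\sigma+t\cE),
\]
where we used the bounds for $Na$ and $\nabla a$ separately. Multiplying by $\kappa$ and using (\ref{compare}), we obtain (\ref{R1}).
\end{proof}

\section{The approximation by plane waves}

Given a beam and a point $z$, we use the coordinates $x=\varphi_sx'$, with $x'$ in the horosphere through $z$. The volume element is $e^{2\rho s}\Omega\,ds\,dx'$, where $\Omega=1$ for $s=0$ and $\partial_s\log\Omega=\mu$.

\begin{lemma}\label{plane}
There is a real solution $F$ of $F''+k^2F=0$ such that the plane wave $u^0=e^{-\rho s}F(s)$ satisfies, for every $R\ge1$,
\[
 \nu^{n-1}\int_{Q_R}\cE(u-u^0)\le C_R\,(A_1\dd+\eps A_1e)(z).
\]
\end{lemma}

\begin{proof}
In this proof constants may depend on $R$. By (\ref{compare}) it suffices to bound the left side by $C\mathcal N^2$, where $\mathcal N^2=\nu^{n-1}\int_{Q_{2R}}(\dd+\eps^2\cE)$. By (\ref{area}) there is a Lipschitz function $\psi(x')\ge0$, supported in $\{\nu D\le1\}$, with $\int\psi\,dx'=1$, $\psi\le C\nu^{n-1}$ and $|\nabla\psi|\le C\nu^n$. We extend it to be constant on flow lines and put
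\[
 P(s)=e^{\rho s}\int\psi u\,\Omega\,dx',\qquad P_1(s)=e^{\rho s}\int\psi W\Omega\,dx'.
\]
The Laplacian is $\partial_s^2+(2\rho+\mu)\partial_s$ plus the Laplacian of the horospheres. Integrating by parts on these, we find $P'=P_1+r_1$ and $P_1'=-k^2P+r_2$, where
\[
 r_1=e^{\rho s}\int\psi\mu u\,\Omega\,dx',\qquad r_2=e^{\rho s}\int\big(\psi(f+\rho\mu u)+\nabla\psi\cdot\nabla^\perp u\big)\Omega\,dx'.
\]
By Cauchy--Schwarz, $\kappa r_1$ and $r_2$ have norm at most $C\mathcal N$ in $L^2(-2R,2R)$. Define $F$ by $F(0)=P(0)$ and $F'(0)=P_1(0)$; it does not depend on $R$. Since $\kappa|\sin ks|/k\le1+|s|$, variation of constants gives
\begin{equation}\label{ode}
 \kappa|P-F|+|P_1-F'|\le C\mathcal N\qquad(|s|\le2R).
\end{equation}

Apply Theorem \ref{buser} to $u\circ\varphi_s$ on the ball $\{\nu D\le2R\}$. It shows that $u$ differs from $\int\psi u\,dx'$ by a function of squared $L^2$-norm at most $C\kappa^{-1}\int\sigma\,dx'$. As $\Omega=1+O(\eps)$, this and (\ref{ode}) yield
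\[
 \nu^{n-1}\int_{Q_{2R}}\kappa^2v^2\le C\mathcal N^2,\qquad v=u-u^0 .
\]
Furthermore $(\Delta+\rho^2+k^2)v=f-\mu Nu^0$, and (\ref{ode}) also gives $\nu^{n-1}\int_{Q_{2R}}(\mu Nu^0)^2\le C\mathcal N^2$. Take a cutoff which is $1$ on $Q_R$, is supported in $Q_{2R}$ and has gradient at most $C\nu$. Testing the equation against $v$ times the square of the cutoff, we get $\nu^{n-1}\int_{Q_R}|\nabla v|^2\le C\mathcal N^2$.
\end{proof}

\begin{definition}
Let $0<\eta<1$, and let $j$ be a positive integer with $\eps\le1/j$. Put
\[
 q=\eta A_1e+jA_1\dd .
\]
A beam is \emph{regular at} $z$ if $q(z)<m(z)$. A \emph{regular sequence} is a sequence of beams, each regular at a marked point $z$, for which $n$ and $\eta$ are fixed and $j\to\infty$. All other data, including $M$ and $k$, may vary.
\end{definition}

Along a regular sequence the right side in Lemma \ref{plane} is $o(m(z))$ for every $R$.

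\begin{lemma}\label{sequence}
There is $c_0=c_0(n)>0$ such that the following holds for all sufficiently late terms of a regular sequence.
\begin{enumerate}
\item $m(z)\asymp F'(0)^2+k^2F(0)^2$.
\item $Nm(z)\le-c_0m(z)$, if $m$ is differentiable at $z$.
\item If $u$ is scaled so that $F'(0)^2+\kappa^2F(0)^2=1$, then for every $R\ge1$
\[
 \nu^{n-1}\int_{\{s\ge-R,\ \nu D\le R\}}e^{-s/4}(\cE+\kappa\sigma)\le C_{R,\eta}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $E_0=F'(0)^2+k^2F(0)^2$. The radial energy of $u^0$ is $E_0e^{-2\rho s}$. Outside $Q_R$ we have $K_0\le CK_1/R$, so this region contributes at most $Cm(z)/(\eta R)$ to $m(z)$. On $Q_R$, Lemma \ref{plane} shows that the measures $K_0e\,dx$ and $E_0K_0\,ds\,dx'$ differ by $o(m(z))$ in total variation. For large fixed $R$, this and (\ref{area}) prove part 1.

The flow expands $D$ at rate at least $1$. Hence
\[
 Nm(z)\le\int_X\Big(\tfrac12\operatorname{sgn}s-(n+2)\frac{\nu D}{1+\nu D}\Big)K_0\,e\,dx .
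\]
Against $E_0K_0\,ds\,dx'$ on $Q_R$, $R\ge3$, the first term in the bracket integrates to zero. The second gives at most $-cE_0$, by (\ref{area}). Thus $Nm(z)\le(-c+C/(\eta R)+o(1))m(z)$, and part 2 follows by taking $R$ large.

In part 3 we have $m(z)\le C$. On the region of integration $K_1\ge c_R\nu^{n-1}e^{-s/4}$, so regularity gives the bound with $e$ in place of $\cE$. Since $\cE\le C(e+\sigma+u^2)$, it remains to treat $u^2$. On $Q_R$ this is done by Lemma \ref{plane}. On a flow line put $v=e^{\rho s}u$ and $\omega=e^{-s/4}\Omega$. Then $v'=e^{\rho s}W$ and $\omega'\le-\omega/8$, whence
\[
 (\omega v^2)'\le-\tfrac1{16}\omega v^2+16\,\omega v'^2 .
\]
Integrate over $s\ge s_0$, average over $s_0\in[-1,0]$ and integrate over $x'$.
\end{proof}

At a point where a beam is not regular we have $m\le q$. So Lemma \ref{means} and part 2 show that, for all $j$ large in terms of $n$ and $\eta$, every beam satisfies
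\begin{equation}\label{decay}
 Nm\le-c_0m+Cq\qquad\text{almost everywhere.}
\end{equation}

\section{The flux of two beams}

Let $S_z$ be the unit sphere in $T_zX$. Consider a ray $r\mapsto\exp_z(rv)$ with $v\in S_z$ and $v\ne-N(z)$. Let $\vartheta(r)$ be its angle with $N$, and put $T=\tan(\vartheta/2)$. Since $\partial_rs=\cos\vartheta=1-2T^2/(1+T^2)$, Theorem \ref{horo} gives
\begin{equation}\label{ray}
 T\le-T'\le(1+\eps)T,\qquad r-s=(1+O(\eps))\log\frac{1+T(0)^2}{1+T(r)^2}.
\end{equation}
The component of the velocity along the horospheres is at most $2T(0)e^{-r}$. Projecting the ray to the horosphere through $z$, we conclude that
\begin{equation}\label{cone}
 \nu T(0)\le L\quad\Longrightarrow\quad 0\le r-s\le C_L\ \text{ and }\ \nu D\le C_L\ \text{ on the whole ray.}
\end{equation}

\begin{definition}
Fix a smooth non-increasing function $\zeta$ which is $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. For $v_0\in S_z$ and positive integers $l,S$ put
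\[
 \psi(v)=\zeta(l\nu|v-v_0|),\qquad\chi(\exp_zrv)=\big(1-\zeta(r-S)\big)\psi(v).
\]
Let $\mathcal T_j(z)$ be the finite set of these $\chi$ with $l,S\le j$ and with $v_0$ in a chosen maximal $1/(j\nu)$-separated subset of $S_z$. We call $\chi$ \emph{adapted} to a beam if $\psi$ is constant on the $1/j$-neighbourhood of $-N(z)$. The \emph{flux} of two beams is
\[
 J_\chi(u_1,u_2)=\int_X(u_1\nabla u_2-u_2\nabla u_1)\cdot\nabla\chi .
\]
\end{definition}

\begin{proposition}\label{twobeams}
Let $j$ be large in terms of $n$ and $\eta$. Suppose that two beams are regular at $z$ and that
\[
 \eta^2/8\le\nu|N_1(z)-N_2(z)|\le1/4 .
\]
Then there is $\chi\in\mathcal T_j(z)$, adapted to both, with
\[
 \kappa\nu^{n-1}|J_\chi(u_1,u_2)|\ge j^{-1}\sqrt{m_1(z)m_2(z)} .
\]
\end{proposition}

\begin{proof}
Suppose there are counterexamples with $j\to\infty$. They form two regular sequences, which we scale as in part 3 of Lemma \ref{sequence}. Then $m_i(z)\le C$, so $\kappa\nu^{n-1}|J_\chi|\le C/j$ for every $\chi\in\mathcal T_j(z)$ adapted to both beams. Put $G_i(x)=\kappa F_i(x/\kappa)$. These functions satisfy
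\[
 G_i''+(k/\kappa)^2G_i=0,\qquad G_i(0)^2+G_i'(0)^2=1,
\]
and hence $|G_i(\kappa s)|\le C(1+|s|)$ and $|G_i'|+|G_i''|\le C$. We write $N_i$ for $N_i(z)$, identify $T_zX$ isometrically with $\mathbb R^n$ so that $N_1$ is fixed, and parametrize $v\in S_z$ as $\exp_{N_1}(p/\nu)$. The parameter $p_2$ of $N_2$ satisfies $\eta^2/8\le|p_2|\le1/2$. Passing to a subsequence, we may assume that $1/\nu$, $p_2$ and the initial data of the $G_i$ converge.

\medskip\noindent\emph{Step 1: reduction to plane waves.}
Consider a sequence of bumps $\psi$ with $l$ fixed, whose functions $\chi$ are adapted to both beams. Assume that $\nu T_1(0)$ and $\nu T_2(0)$ stay bounded on the support of $d\psi$. Assume also that, for each $S$, the shell $\{S+1\le r\le S+2,\ v\in\operatorname{supp}\psi\}$ stays in a box of fixed size $R$ for each beam. From now on constants may depend on $\eta$ and on the sequence of bumps, but not on $j$ or $S$.

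Split $\nabla\chi$ into its radial and angular parts. The angular part has size at most $C\nu e^{-r}$, and its scalar product with the field $\nabla b_i$ is $O(e^{-r})$ by (\ref{ray}). Its contribution to $\kappa J_\chi$ therefore has integrand at most
\[
 Ce^{-r}\sum_{i=1,2}(\cE_i+\kappa\sigma_i).
\]
By (\ref{cone}) and Lemma \ref{sequence}, its contribution to $\kappa\nu^{n-1}J_\chi$ is $O(e^{-3S/4})$.

The radial part is supported in the shell. There, at a cost $o(1)$, we may replace $u_i$ by $u_i^0$, by Lemma \ref{plane}, and the volume element by $\sinh^{n-1}r\,dr\,dv$, by Rauch's theorem. We obtain
\begin{equation}\label{shell}
 \limsup_{j\to\infty}\Big|\int\zeta'(r-S)\,\Theta(r)\,dr\Big|\le Ce^{-3S/4},
\end{equation}
where
\[
 \Theta(r)=(\nu\sinh r)^{n-1}\int_{S_z}\psi\,e^{-\rho(s_1+s_2)}\Big(c_2G_1G_2'-c_1G_1'G_2+\frac\rho\kappa(c_1-c_2)G_1G_2\Big)dv .
\]
Here $c_i=\partial_rs_i$, and $G_i$, $G_i'$ are evaluated at $\kappa s_i$.

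\medskip\noindent\emph{Step 2: the forward directions.}
Take bumps supported in $\{|p|\le1\}$. They satisfy the assumptions of Step 1, by (\ref{cone}). Put $a_i(v)=\log(1+T_i(0)^2)$, which is $O(1/\kappa)$ on this set. By (\ref{ray}),
\[
 \kappa s_i=\kappa(r-a_i)+O(\eps+e^{-2r}),\qquad c_i=1+O(e^{-2r}).
\]
The Wronskian $\mathcal W(y)=G_1(x)G_2'(x+y)-G_1'(x)G_2(x+y)$ does not depend on $x$. So for $r\ge1$
\[
 \Theta(r)=(\nu/2)^{n-1}\int_{S_z}\psi\,e^{\rho(a_1+a_2)}\,\mathcal W\big(\kappa(a_1-a_2)\big)\,dv+O\big(r^2(\eps+e^{-2r})\big).
\]
The main term does not depend on $r$. Since $S$ in (\ref{shell}) is arbitrary, it tends to zero as $j\to\infty$.

On $\{|p|\le1\}$ the functions $\kappa(a_1-a_2)$ converge uniformly to a continuous function $\omega(p)$, and $\omega(0)<0<\omega(\lim p_2)$. We can let the centres of the bumps converge to any point of the open unit ball, and we can take $l$ arbitrarily large. Hence the limit of $\mathcal W$ vanishes on an interval. Being analytic, it vanishes identically.

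The limits of the $G_i$ thus satisfy $G_1(0)G_2'=G_1'(0)G_2$. Neither is zero, so $G_1(0)\ne0$, and $G_2(y)$ is a multiple of $e^{\alpha y}$ with the real number $\alpha=G_1'(0)/G_1(0)$. The differential equation gives $\alpha^2=-\lim(k/\kappa)^2$. We conclude that $\alpha=0$, that $k\to0$, and that both limits are constant. Changing the signs of the $u_i$, we may assume that both are $1$.

\medskip\noindent\emph{Step 3: the threshold.}
Now $\nu\to1$, and $N_1,N_2$ have distinct limits. Take bumps whose centres converge to $-\lim N_2$, with $l$ so large that their supports stay away from $-N_1$. They equal $1$ on a fixed neighbourhood of $-\lim N_2$. As $\nu$ is bounded, Step 1 applies again. By (\ref{ray}) and dominated convergence, $\Theta(r)$ converges, boundedly on each shell, to
\[
 \Theta_\infty(r)=\rho\sinh^{n-1}r\int_{S_z}\psi\,e^{-\rho(s_1+s_2)}(c_1-c_2)\,dv .
\]
In this formula $T_i(r)=e^{-r}T_i(0)$ and $e^{s_i}=e^r(1+T_i(r)^2)/(1+T_i(0)^2)$. Let $\phi$ be the angle between $v$ and $-\lim N_2$. On the support of $\psi$ we have, for $r\ge1$,
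\[
 \sinh^{n-1}r\;e^{-\rho(s_1+s_2)}\asymp(\phi^2+e^{-2r})^{-\rho},\qquad c_1-c_2\ge-Ce^{-2r}.
\]
The integral of $(\phi^2+e^{-2r})^{-\rho}$ over the sphere is $O(r)$, and its integral over $\{\phi\le e^{-r}\}$ is at least $c$. On this cap $T_2(r)\ge1$, that is, $c_2\le0$. For large $r$ we also have $\psi=1$ and $c_1\ge1/2$ there. Hence $\Theta_\infty(r)\ge c-Cre^{-2r}$, which contradicts (\ref{shell}) for large $S$.
\end{proof}

\section{The density of states}

Let $I$ be an interval in a fixed bounded set of energies, with $\tau(I)>0$. Choose $\xi_0\in\partial X$, and for $y\in\gamma\cF$, $\gamma\in\Gamma$, consider the beam
\[
 u_y=E_I(\cdot,y),\qquad\xi_y=\gamma\xi_0 .
\]
The objects attached to it carry the index $y$. All families $F_y(x)$ below satisfy $F_{\gamma y}(\gamma x)=F_y(x)$. If such a family is non-negative, unfolding gives the mass transport identity
\begin{equation}\label{unfold}
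 \int_\cF\int_XF_y(x)\,dx\,dy=\int_\cF\int_XF_y(x)\,dy\,dx .
\end{equation}
We assume that $j$ is so large that (\ref{decay}) and Proposition \ref{twobeams} hold, and that $\eps\le\eta^2/8$. Constants $C'$ may depend on all the data, including $M$ and $k$, but not on $I$ or on points of $X$.

Put $\mm(z)=\int_Xm_y(z)\,dy$. For all $z$ we have
\begin{equation}\label{total}
 \tau(I)/C'\le\mm(z)\le C'\tau(I),\qquad\int_XA_1\cE_y(z)\,dy\le C'\tau(I).
\end{equation}
Indeed, both functions are $\Gamma$-invariant, and their logarithms are $C\nu$-Lipschitz by Lemma \ref{means}. By that lemma and (\ref{unfold}), their integrals over $\cF$ are comparable with $\int_\cF\|u_y\|^2dy=\tau(I)$, up to a factor $C'$.

The next lemma rests on the commutator bound behind the virial theorem.

\begin{lemma}\label{pairs}
Let $\mathcal P_z$ be the set of pairs $(y,y')$ whose beams satisfy the hypotheses of Proposition \ref{twobeams} at $z$. Then
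\[
 \iint_{\mathcal P_z}m_y(z)m_{y'}(z)\,dy\,dy'\le C'|I|\,\tau(I).
\]
\end{lemma}

\begin{proof}
Fix $\chi\in\mathcal T_j(z)$. By Green's formula, $J_\chi(u_y,u_{y'})$ is the kernel of $E_I\chi HE_I-E_IH\chi E_I$. Subtracting the midpoint of $I$ from $H$ shows that this operator has norm at most $|I|$.

Let $U$ be the set of $y$ for which $\chi$ is adapted to $(u_y,\xi_y)$. For such $y$, (\ref{cone}) gives $|\nabla\chi|\le C'K_1(z,\cdot)$. The definition of the flux expresses the compression of our operator to $L^2(U)$ as an integral of operators of rank at most two. So the trace norm of the compression is at most
\[
 2\int_X|\nabla\chi|\Big(\int_Uu_y^2\,dy\Big)^{1/2}\Big(\int_U|\nabla u_y|^2dy\Big)^{1/2}dx\le C'\int_XA_1\cE_y(z)\,dy\le C'\tau(I).
\]
The square of the Hilbert--Schmidt norm is at most the operator norm times the trace norm. Hence $\iint_{U\times U}J_\chi^2\le C'|I|\tau(I)$. Now sum over the at most $C'$ elements of $\mathcal T_j(z)$ and apply Proposition \ref{twobeams}.
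\end{proof}

\begin{definition}
Let $\alpha=\eta/4$ and $\phi(t)=(1+t)^{-n-1}$. We define functions on $X$ by
\begin{gather*}
 t_{yy'}=\frac{\nu|N_y-N_{y'}|+\eps}{\alpha},\qquad h_y=\int_X\phi(t_{yy'})\,m_{y'}\,dy',\\
 \cR_y=\frac1{h_y}\int_X\phi(t_{yy'})\Big[\Big(\frac{t_{yy'}}{1+t_{yy'}}+\alpha t_{yy'}\Big)m_{y'}+q_{y'}\Big]dy' .
\end{gather*}
Thus $h_y$ is the mass of the beams which are almost parallel to the beam $y$.
\end{definition}

\begin{lemma}\label{merge}
The functions $\log h_y$ and $\log\cR_y$ are $C\nu$-Lipschitz, and
\begin{gather}
 N_y\log h_y\le-c_0+C\cR_y\qquad\text{almost everywhere},\label{drift}\\
 \int_Xm_y\cR_y\,dy\le C\eta\,\mm+C\int_Xq_y\,dy+C'|I|.\label{packing}
\end{gather}
\end{lemma}

\begin{proof}
Write $t=t_{yy'}$ and $\theta=|N_y-N_{y'}|$. By Theorem \ref{horo} we have $|\nabla\theta|\le C(\theta+\eps)$ and $|N_y\theta|\le|\nabla_{N_y}N_{y'}|\le2\theta$. So $|\nabla t|\le C\nu t$ and $|N_yt|\le2t$. Together with Lemma \ref{means}, this gives the Lipschitz bounds. It also gives $|N_y\phi(t)|\le C\phi(t)\,t/(1+t)$. By (\ref{decay}),
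\[
 N_ym_{y'}\le N_{y'}m_{y'}+C\nu\theta\,m_{y'}\le(-c_0+C\alpha t)m_{y'}+Cq_{y'} .
\]
This proves (\ref{drift}).

For (\ref{packing}) we fix a point $z$. Partition $S_z$ into cells of diameter at most $\alpha/\nu$ such that, for $T\ge1$, every ball of radius $T\alpha/\nu$ meets at most $CT^{n-1}$ cells. If $N_y$ and $N_{y'}$ lie in the same cell, then $t\le2$. So the integral of $m_y/h_y$ over all $y$ with $N_y$ in a given cell is at most $1/\phi(2)$. Summing over the cells, we get
\begin{equation}\label{cells}
 \int_X\frac{m_y}{h_y}(1+t)\phi(t)\,dy\le C\qquad\text{for every }y' .
\end{equation}
We always have $\alpha t\le\eta(1+t)$. If $t\notin[\eta,1/\eta]$, then also $t/(1+t)\le\eta(1+t)$. By (\ref{cells}), the left side of (\ref{packing}) is therefore at most
\[
 C\eta\,\mm+C\int_Xq_y\,dy+\iint_{\{\eta\le t\le1/\eta\}}\frac{m_ym_{y'}}{h_y}\,\phi(t)\,dy\,dy' .
\]
Consider the last integral. The pairs for which the beam $y'$ is not regular at $z$ contribute at most $C\int q_y\,dy$, by (\ref{cells}). The pairs for which the beam $y$ is not regular contribute at most $\int q_y\,dy$, by the definition of $h_y$. All other pairs lie in $\mathcal P_z$. Since $h_y\ge\tau(I)/C'$ by (\ref{total}), they contribute at most $C'|I|$ by Lemma \ref{pairs}.
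\end{proof}

\begin{theorem}\label{main}
For every $n\ge2$ there is $\eps_n>0$ with the following property. Let $M$ be a smooth closed connected Riemannian $n$-manifold with $-1-\eps_n\le\sec\le-1$, and let $V\in C^\infty(M,\mathbb R)$ satisfy $|V|\le\eps_n$. Then for every $\Lambda>0$ there is a constant $C_{M,V,\Lambda}$ such that
\[
 \tau(I)\le C_{M,V,\Lambda}\,|I|\qquad\text{for all intervals }I\subset[-\Lambda,\Lambda].
\]
Consequently $-\Delta+V$ has purely absolutely continuous spectrum on the universal cover of $M$. In particular it has no $L^2$-eigenfunctions there.
\end{theorem}

\begin{proof}
We will choose $\eta$, $j$, a number $\delta>0$, and $\eps$, in this order and depending only on $n$. Then $\eps_n=\eps^{2n+2}$ ensures (\ref{pinch}).

Suppose the estimate fails. Then there is a sequence of intervals $I$ of positive length with $\tau(I)/|I|\to\infty$. Since $\tau$ is locally finite, we may assume that they converge to a point $\lambda$ of the spectrum. We take
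\[
 k^2=\max(\lambda-\rho^2,\eps),
\]
so that $|\rho^2+k^2-\lambda|\le2\eps$. Below, $o(1)$ refers to this sequence, along which $M$ and $k$ are fixed.

\medskip\noindent\emph{The weight.}
With $\varphi_s$ the flow of $N_y$, put
\[
 \ell_y(x)=\int_0^1\log h_y(\varphi_sx)\,ds,\qquad w_y=\exp(-\delta\ell_y/\kappa).
\]
By Lemma \ref{merge} we have $|\nabla\ell_y|\le C\nu$. Since $t_{yy'}\le3\nu/\alpha$, we also have $|\ell_y-\log\mm|\le C\nu/\alpha$. We require $\delta\le c\alpha$. Then $\log w_y$ is $\frac18$-Lipschitz and
\begin{equation}\label{weight}
 w_y\asymp\mm^{-\delta/\kappa}.
\end{equation}
In particular $\sup w_y\le C'\inf w_y$, by (\ref{total}). We abbreviate
\[
 \av F=\int_\cF\int_XF_y(x)w_y(x)\,dx\,dy,
\]
and note that $0<\av e<\infty$. We have
\[
 f_y=(V+\rho^2+k^2-\lambda)u_y-(H-\lambda)u_y,
\]
and $\|(H-\lambda)u_y\|=o(1)\|u_y\|$ uniformly in $y$. So (\ref{compare}) gives, for late terms of the sequence,
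\begin{equation}\label{fsmall}
 \av{\kappa^2f^2}\le C\eps\av e .
\end{equation}

\medskip\noindent\emph{The drift.}
The function $\cR_y$ varies by a bounded factor on balls of radius $1/\nu$. Hence (\ref{drift}) and (\ref{area}) give, for almost all $x$,
\[
 N_y\ell_y(x)\le-c_0+C\int_0^1\cR_y(\varphi_sx)\,ds\le-c_0+C\int_{d(z,x)\le2}K_0(z,x)\cR_y(z)\,dz .
\]
Multiplying by $e_yw_y$ and integrating, we get $\av{e\,N\ell}\le-c_0\av e+C\av{m\cR}$. By (\ref{unfold}) and (\ref{weight}), we may estimate $\av{m\cR}$ by integrating (\ref{packing}) against $\mm^{-\delta/\kappa}$ over $\cF$. Here $C'|I|=o(1)\,\mm$, by (\ref{total}). With Lemma \ref{means} and (\ref{fsmall}) we obtain
\[
 \av{m\cR}\le(C\eta+o(1))\av m+C\av q\le(C\eta+Cj\eps+o(1))\av e+Cj\av{\kappa\sigma}.
\]
The constants $c_0$ and $C$ do not depend on $\eta$. So we can fix $\eta=\eta(n)$, and then $j$, such that
\begin{equation}\label{negative}
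 \av{e\,N\ell}\le\big(-\tfrac34c_0+Cj\eps+o(1)\big)\av e+Cj\av{\kappa\sigma}.
\end{equation}

\medskip\noindent\emph{The contradiction.}
The field $\Phi_y$ of Proposition \ref{rellich} and the right side of (\ref{R1}) are integrable, while $w_y$ and $\nabla w_y$ are bounded. We multiply (\ref{R1}) by $w_y$ and integrate by parts, using cutoffs which exhaust $X$. Since $\kappa\nabla w_y=-\delta w_y\nabla\ell_y$, this and (\ref{fsmall}) give
\[
 \tfrac12\av{\kappa\sigma}\le C\sqrt\eps\,\av{e+\kappa\sigma}+\delta\av{\Phi\cdot\nabla\ell}.
\]
By (\ref{R2}) and $|\nabla\ell|\le C\nu$,
\[
 \Phi\cdot\nabla\ell\le e\,N\ell+\big(\tfrac14c_0+C\eps\big)e+C\kappa\sigma .
\]
Inserting (\ref{negative}), we arrive at
\[
 \big(\tfrac12-C\delta j-C\sqrt\eps\big)\av{\kappa\sigma}+\big(\tfrac12\delta c_0-C\sqrt\eps-C\delta j\eps-o(1)\big)\av e\le0 .
\]
Choose $\delta$ so that also $C\delta j\le1/4$, and then choose $\eps$ small. Both brackets are then positive for late terms of the sequence. This contradicts $\av e>0$ and proves the estimate.

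It follows that $\tau$ vanishes on Lebesgue null sets. Hence so does the spectral measure of $H$, and the spectrum is purely absolutely continuous.
\end{proof}

\end{document}
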